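\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{uthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Grass}{Grass}
\DeclareMathOperator{\Ann}{Ann}

\title{The simultaneous Waring problem for vector spaces of forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cW$ be a general $c$-dimensional vector space of complex forms of degree $d\ge 2$ in $n+1$ variables, with $c\ge2$, and let $N=\binom{n+d}{d}$. We show that the least number of linear forms whose $d$-th powers span a space containing $\cW$ is $\max\{c,\lceil cN/(c+n)\rceil\}$. The only exceptions are pencils of plane cubics, and nets of quadrics in an even number $n+1\ge4$ of variables; these need one more linear form (Theorem A). For every $s$ we also find the dimension of the family of spaces having a decomposition of length $s$ (Theorem B). This classifies the Grassmann defective Veronese varieties, and proves the conjecture of Abo and Brambilla on secant varieties of Segre--Veronese varieties in all bidegrees $(1,d)$, $d\ge2$. Both results come from an interpolation theorem for vectors of forms (Theorem C). Key tools are specializations along rational normal curves, colliding pairs of points, and, for quadrics, a criterion for conditions of rank two to be independent.
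\end{abstract}

\tableofcontents

\section{Introduction}
Section \ref{defs} defines simultaneous decompositions and the interpolation problem that governs them. Section \ref{main} states the results and compares them with earlier work, and Section \ref{reduce} reduces the proof to certain critical cases. Section \ref{special} develops two specializations. We treat forms of degree at least three in Section \ref{high}, by restriction to a hyperplane, and quadrics in Section \ref{quadrics}, by restriction to a linear space of codimension two. Section \ref{last} gives an application to uniqueness of decompositions, and some open problems.

\subsection{Simultaneous decompositions and marked points}\label{defs}
Let $n\ge1$ and let $R=\C[x_0,\ldots,x_n]$ act by differentiation on the dual polynomial ring $\cR$. We write $N=N(n,d)=\dim R_d$ and $a^+=\max\{a,0\}$.

\begin{definition}
For a subspace $\cW\subset\cR_d$, let $\mu(\cW)$ be the least $s$ such that $\cW\subset\langle \ell_1^d,\ldots,\ell_s^d\rangle$ for some $\ell_i\in\cR_1$. Let $\mu(n,d,c)$ be its value for a general $\cW$ of dimension $c$. For $c\le s\le N$, let $\Sigma_s\subset\Grass(c,\cR_d)$ be the closure of $\{\cW\mid\mu(\cW)\le s\}$.
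\end{definition}

By apolarity, $\mu(\cW)$ is the least number of points of $\PP^n$ whose coordinate ring has the level algebra $R/\Ann\cW$ as a quotient (see \cite{IK}).

\begin{definition}
A \emph{mark} at $p\in\PP^n$ is a nonzero functional $\lambda\in(\C^c)^*$. A \emph{configuration} is a finite set $Z\subset\PP^n$ with marks at some of its points. A \emph{solution} of degree $d$ is a vector $F=(F_1,\ldots,F_c)\in R_d^c$ that vanishes on $Z$, such that the form $\lambda F$ is singular at $p$ for each mark $(p,\lambda)$. For $0\le t\le s$ we let
\[
h=h(c,t,s)=h^{n,d}(c,t,s)
\]
be the dimension of the space of solutions for $s$ general points, $t$ of which carry one general mark. Throughout,
\[
k=N-s,\qquad f=s-t,\qquad \chi=ck-tn .
\]
\end{definition}

For $s\le N$ the forms through $Z$ make up a space of dimension $k$, and each mark imposes at most $\min\{n,k\}$ conditions. Hence
\begin{equation}\label{expected}
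h(c,t,s)\ge (ck-t\min\{n,k\})^+ .
\end{equation}
The right side is $\chi^+$ when $t\ge c$ or $k\ge n$.

\begin{lemma}[Terracini; see \cite{CaCh,DF}]\label{terracini}
The $s$-th secant variety of $\PP^{c-1}\times\PP^n$, embedded by $\mathcal O(1,d)$, has codimension $h(c,s,s)$. When $c\le s\le N$, so does $\Sigma_s$.
\end{lemma}
\begin{proof}
The differential of $(\lambda_i,\ell_i)_i\mapsto\sum\lambda_i\otimes\ell_i^d$ has image
\[
\textstyle\sum_i\bigl((\C^c)^*\otimes\ell_i^d+\lambda_i\otimes\ell_i^{d-1}\cR_1\bigr),
\]
whose annihilator is the space of solutions. When $c\le s\le N$, the general $c$-tuple $\sum\lambda_i\otimes\ell_i^d$ is linearly independent, and taking its span preserves codimension.
\end{proof}

\subsection{Background and main results}\label{main}
For binary forms, the length of a simultaneous decomposition is controlled by the order of the level ideal $\Ann\cW$. A.~Iarrobino used this to solve a refined simultaneous Waring problem through the Hilbert function strata of level algebras \cite[\S3.1]{I}; see also E.~Carlini \cite{Ca}. In more variables the Hilbert function no longer gives the answer. We solve the problem in any number of variables. In all three theorems $d\ge2$ and $c\ge2$.

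\begin{uthm}[A]
For $c\le N$ we have
\[
\mu(n,d,c)=\max\Bigl\{c,\Bigl\lceil\frac{cN}{c+n}\Bigr\rceil\Bigr\},
\]
except when $(n,d,c)=(2,3,2)$, or when $(d,c)=(2,3)$ and $n\ge3$ is odd. In these cases $\mu$ is greater by one.
\end{uthm}

\begin{uthm}[B]
For $c\le s\le N$ we have $\dim\Sigma_s=\min\{sn+c(s-c),\,c(N-c)\}$, except for
\[
(n,d,c,s)=(2,3,2,5),\quad(3,2,5,6),\quad(2i+1,2,3,3i+2)\ \ (i\ge1),
\]
where it is smaller by one. The $s$-th secant variety of $\PP^{c-1}\times\PP^n$ embedded by $\mathcal O(1,d)$ is defective exactly in these cases and in the unbalanced range $N-n<s<\min\{c,N\}$.
\end{uthm}

\begin{uthm}[C]
For $0\le t\le s\le N$, equality holds in \eqref{expected} outside the following \emph{exceptional cases}, in which $h$ is greater by one:
\begin{enumerate}[\rm(i)]
\item $(n,d,c)=(2,3,2)$ and $t=s=5$;
\item $d=2$, $c=3$, $n\ge3$ odd, and $t=s=(3n+1)/2$;
\item $(n,d)=(3,2)$, $c\in\{3,4,5\}$, $t=c+1$ and $s=6$.
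\end{enumerate}
\end{uthm}

Theorems A and B follow at once from Lemma \ref{terracini} and the case $t=s$ of Theorem C. The unmarked points in Theorem C are what allows an induction.

The problem goes back to E.~Toeplitz \cite{To}, F.~London \cite{Lo} and A.~Terracini \cite{Te}. The case $c=1$ is the theorem of J.~Alexander and A.~Hirschowitz \cite{AH1}. Carlini and J.~Chipalkatti added the defective examples $(3,2,5,6)$ and $(5,2,3,8)$ to the two classical ones \cite{CaCh}; for the whole family of nets see \cite{O} and \cite[Theorem 5.3]{AB1}. That the list in Theorem B is complete was conjectured by H.~Abo and M.~C.~Brambilla \cite[\S5]{AB1}, \cite[\S5]{AB2}.

Pencils, $c=2$, were settled by E.~Ballico, A.~Bernardi and M.~V.~Catalisano \cite{BBC}, after \cite{Te,DF,Abr}. For $d\ge3$, Bernardi, Carlini and Catalisano proved non-defectivity outside a window of $c-1$ values of $s$ around $cN/(c+n)$ \cite{BCC}. For $d=2$ the answer was known for $c\le3$ \cite{AB1} and for $c=n+1,n+2$ \cite{A}, and M.~Dole\v z\'alek and N.~Ken recently gave a computer-assisted proof for $n\gg c^3$ \cite{DK}. The general bounds of \cite{BlCa} also leave a window of values of $s$ open, and the classification in \cite{ABGO} requires every factor to have degree at least three.

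Apart from the known defectivity in (ii), the proof of Theorem C uses three results from the literature.

\begin{theorem}\label{known}
\begin{enumerate}[\rm(a)]
\item \cite{AH1} For $d\ge3$, the forms singular at $t$ general points make up a space of dimension $(N-t(n+1))^+$, except for $(n,d,t)=(2,4,5)$, $(3,4,9)$, $(4,3,7)$, $(4,4,14)$, where the dimension is $1$ instead of $0$.
\item \cite{Abr,BBC} For $n\ge3$ we have $h^{n,3}(2,t,t)=(2N-t(n+2))^+$.
\item \cite{HH} For $n\ge3$, a union of $e$ general lines in $\PP^n$ imposes $\min\{3e,N(n,2)\}$ conditions on quadrics.
\end{enumerate}
\end{theorem}

Several of our methods have antecedents. The splitting \eqref{split} and the use of unmarked points follow \cite{AOP,AB2}. For $d\ge3$ and $t=s$, Lemma \ref{balanced} is essentially the theorem of \cite{BCC}. Lemma \ref{limit} is a form of the differential Horace method \cite{AH1,AH2}. Specializing to linear spaces of higher codimension comes from \cite{BO} and, for quadrics, from \cite{AB1}. Lemma \ref{ranktwo} is in the spirit of L.~Lov\'asz's work on independent lines \cite{Lov}. What is new is a set of specializations that move a prescribed number of conditions onto the linear space, so that no window remains. They are given in Lemma \ref{curve}, Proposition \ref{hyper} and Section \ref{codimtwo}. Our arguments need no computer calculation.

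\subsection{Reduction to the critical cases}\label{reduce}
By semicontinuity, $h$ is at most the dimension of the solutions of any special configuration, or of any limit of such solution spaces. Also, two open conditions on an irreducible family may be checked at different members of the family. We use both facts without further mention.

Let $\omega_1,\ldots,\omega_c$ be the coordinate functionals on $\C^c$. Taking $t'$ marks in the span of the first $c'$ of them, and $t''$ marks in the span of the other $c''$, gives
\begin{equation}\label{split}
h(c'+c'',t'+t'',s)\le h(c',t',s)+h(c'',t'',s).
\end{equation}
When $d=2$, a solution $F$ satisfies
\begin{equation}\label{line}
\lambda F=0\text{ on the line }pp',\quad\text{for each mark $(p,\lambda)$ and each $p'\in Z$, $p'\ne p$.}
\end{equation}
If also $c=2$ and the marks are general, then $F$ vanishes on the span of the marked points. Thus
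\begin{equation}\label{pencil}
h^{n,2}(2,t,s)=0\quad\text{for }t\ge n+1.
\end{equation}

\begin{lemma}\label{scalar}
For $c=1$, equality holds in \eqref{expected} in each of these cases: $t\le1$; $n=1$; $d\ge3$ and $t<s$; $d=2$ and $k<2n$.
\end{lemma}
\begin{proof}
General points impose independent conditions on a linear system until it is empty. The first two cases are then clear, and the third follows from Theorem \ref{known}(a). For the fourth, two singular points impose $2n+1$ conditions on quadrics, so $h=0$ for $t\ge2$.
\end{proof}

\begin{lemma}\label{balanced}
Let $c\ge2$, and let $Z$ be $s$ general points, with $t$ general marks at distinct points.
\begin{enumerate}[\rm(a)]
\item If $d\ge2$ and $n\lceil t/c\rceil\le k$, the solutions have dimension $ck-tn$. This remains true when some points carry two of the $t$ marks, provided that at least two points do not, and that $c\ge4$ if $d=2$.
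\item If $d\ge1$ and $n\lfloor t/c\rfloor\ge k$, there is no nonzero solution.
\end{enumerate}
\end{lemma}
\begin{proof}
Number the marks so that those sharing a point are consecutive and come first. Let $S_j$ be the set of points carrying a mark whose number is $j$ modulo $c$.

If $d\ne2$, specialize the marks of the class $S_j$ to $\omega_j$. The case $d=1$ is then clear. For $d\ge3$, each $S_j$ either misses a point of $Z$ or has at most one element. By Lemma \ref{scalar}, $F_j$ varies in a space of dimension $(k-n|S_j|)^+$, which gives (a) and (b).

Let $d=2$. Put $j'=j+2$ if $c\ge4$ and $j'=j+1$ otherwise, modulo $c$. Then $S_j\cap S_{j'}=\emptyset$. Take the marks of $S_j$ to be $\omega_j+\tau\alpha_p\omega_{j'}$, with distinct constants $\alpha_p$. By \eqref{line}, $F_{j'}$ vanishes on the span of $S_j$. In the limit $\tau\to0$ it is also singular along the span of $S_{j'}$. Let $u=|S_j|$ and $v=|S_{j'}|$. If $u+v\le n+1$, we may take these points as coordinate points, and we find that $F_{j'}$ lies in a space of dimension
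\begin{equation}\label{block}
\Bigl(k-vn+\tbinom v2-\tbinom u2\Bigr)^+ .
\end{equation}
In (a), let $\beta=\lceil t/c\rceil$. Then $(u+v)(n+2)/2\le\beta n+s\le N$, so $u+v\le n+1$. Also $vn-\binom v2+\binom u2\le\beta n\le k$. Hence the numbers \eqref{block} sum to $ck-tn$. In (b), discard marks so that $u=v=\lfloor t/c\rfloor$. Either $u+v\le n+1$ and \eqref{block} is zero, or $S_j\cup S_{j'}$ spans $\PP^n$ and again $F_{j'}=0$.
\end{proof}

\begin{definition}
Write $k=qn+\rho$ with $0\le\rho<n$, and $t=cq+e$. The case $(n,d,c,t,s)$ is \emph{critical} if it is not exceptional,
\[
q\ge1,\qquad \rho>0,\qquad 0<e<c,\qquad -n<\chi<c,
\]
and either $c\le n$, or $c=n+1$, $d=2$ and $q\ge2$.
\end{definition}

We prove Theorem C by induction on $n$, and for fixed $n$ by induction on $c$. The inductive hypothesis is in force from now on.

\begin{proposition}\label{critical}
It suffices to treat the exceptional cases, the cases $d=2$, $n\in\{2,3\}$, and the critical cases.
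\end{proposition}
\begin{proof}
If $t\le c$, use \eqref{split} to split into scalar problems with at most one mark each. If $t>c$ and $k\le n$, the case $t=c$ gives $h=0$. So let $t>c$ and $k>n$; we must show $h\le\chi^+$.

If $\chi\ge c$ we add an unmarked point, using $h(c,t,s)\le h(c,t,s+1)+c$. If $\chi\le-n$ we remove a mark. Both operations preserve $t>c$ and $k>n$. They give $t<s$, so they do not lead to an exceptional case. Thus we may assume $-n<\chi<c$. By Lemma \ref{balanced} we may assume $\rho>0$ and $0<e<c$.

If $c>n$, then \eqref{split} gives
\[
h\le\begin{cases}h(n,t,s)+(c-n)k&\text{if }t\le k,\\ h(n,k,s)+h(c-n,t-k,s)&\text{if }t>k.\end{cases}
\]
No term here is exceptional: case (i) could arise only from $(n,d,t,s)=(2,3,5,5)$ with $c\ge3$, where $e<0$. By induction and Lemma \ref{scalar} the right side is $\chi^+$, unless $c=n+1$, $d=2$ and $q\ge2$ with $n>1$.
\end{proof}

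In the exceptional cases the inequality \eqref{expected} is strict. In (i), multiply the conic through the five points by a nonzero $G\in R_1^2$ satisfying the five conditions $\lambda_iG(p_i)=0$. Since also $h\le h(1,2,5)+h(1,3,5)=1$, this settles (i). For (ii) see \cite{O} or \cite[Theorem 5.3]{AB1}. In (iii), a vector $F$ vanishing on $Z$ restricts on the twisted cubic through $Z$ to a fixed sextic times a vector $v\in\C^c$. The derivatives along the curve give $c+1$ dependent conditions $\lambda_iv=0$. The upper bounds in (ii) and (iii) are proved in Section \ref{quadrics}.

\section{Two specializations}\label{special}
We put
\[
N_0=N(n-1,d-1),\quad N_1=N(n-1,d),\quad N_2=N(n,d-1),\quad N_3=N(n,d-2),
\]
so that $N=N_1+N_2$ and $N_2=N_0+N_3$. Let $H$ be the hyperplane $x_0=0$.

\subsection{Points on a rational normal curve}
Suppose that all the marked points lie on $H$. Their normal derivatives give $t=cq+e$ conditions on the multiples of $x_0$, whereas unmarked points give conditions only in multiples of $c$. A curve moves the $e$ surplus conditions to $H$.

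\begin{lemma}\label{curve}
Let $d\ge2$, $q\ge1$ and $0<e<\min\{c,n\}$. Suppose that $t+k-q\le N_1$ and $q+e<N_0$. Put $s_1=N_1-k+q$. Then
\[
h\le\max\{h^{n-1,d}(c,t,s_1)-e,\ h^{n-1,d}(c,t,s_1+1)\}.
\]
If neither case on the right is exceptional, then $h=\chi^+$.
\end{lemma}
\begin{proof}
Put $s_1\ge t$ general points on $H$, including all the marked ones. Let $\cC$ be the space of solutions on $H$, and let $p'\in H$ be general. The marks span $(\C^c)^*$, so we can choose $e$ of them, $(p_i,\lambda_i)$ for $i\le e$, whose restrictions to $\{E(p')\mid E\in\cC\}$ have maximal rank. The subspace of $\cC$ where $\lambda_iE(p')=0$ for all $i\le e$ then has the dimension on the right of the inequality.

Let $C$ be a rational normal curve of degree $e+1$ meeting $H$ in $p_1,\ldots,p_e,p'$. Since $C$ is arithmetically Cohen--Macaulay, the restriction of $(I_C)_{d-1}$ to $H$ has dimension $N_0-e-1\ge q$. There are $N_2-q$ points left. Put $(e+1)(d-1)+1$ of them on $C\setminus H$, and leave the other $\dim(I_C)_{d-1}-q$ general.

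Now $C$ contains $(e+1)d$ points of $Z$. For a solution $F$ and $i\le e$, the form $\lambda_iF$ therefore vanishes on $C$, and hence at $p'$. It remains to show that a solution $F=x_0G$ is zero. Here $G$ vanishes on $C$ and at the general points, and $\lambda_iG(p_i)=0$ for the other $cq$ marks. To see that this forces $G=0$, specialize $q$ of these marks to each $\omega_j$. Then $G_j\in(I_C)_{d-1}$ satisfies $q$ independent conditions on $H$, and the general points give $G_j=0$.

For the last statement, the values of $\chi$ for the two cases on $H$ are $\chi+e$ and $\chi+e-c$.
\end{proof}

\subsection{Points approaching a linear space}
Divide the variables into two sets $(x,y)$, and let $\Pi$ be the linear space $x=0$. Write
\[
F=E(y)+L(x,y)+Q(x,y)+\cdots
\]
according to the degree $0,1,2,\ldots$ in $x$. We consider families $Z_\tau$, $\tau\ne0$, made of a fixed configuration and of moving points of two kinds:
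\begin{itemize}
\item a \emph{single} is a point $(\tau\xi,p)$ with a mark $\lambda$;
\item a \emph{pair} is two points $(\pm\tau\xi,p)$ with marks $\lambda_\pm$.
\end{itemize}
Let $\cT$ be a vector space that contains $E$ for every solution $F$ of every $Z_\tau$. Let $\cT_0\subset\cT$ be the subspace where $\lambda E(p)=0$ for each single, and $E(p)=0$ for each pair. Let $\cS$ be the space of solutions of the fixed configuration that have $E=0$ and satisfy
\begin{align}
L(\xi,p)=0,\quad d(\lambda L)(\xi,p)&=0\quad\text{for each moving point and its mark $\lambda$},\label{lim1}\\
\lambda_\pm Q(\xi,p)&=0\quad\text{for each pair}.\label{lim2}
\end{align}

\begin{lemma}\label{limit}
For general $\tau$, the solutions of $Z_\tau$ have dimension at most $\dim\cT_0+\dim\cS$.
\end{lemma}
\begin{proof}
Choose a complement $\cT'$ to $\cT_0$ in $\cT$. It suffices to show that the limit at $\tau=0$ of the spaces of solutions with $E\in\cT'$ lies in $\cS$. Let $F_\tau$ be a family of such solutions, regular at $\tau=0$.

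For a single, the polynomial $u\mapsto\lambda F_\tau(u\xi,p)$ has a double root at $\tau$. For a pair, $u\mapsto F_\tau(u\xi,p)$ has the roots $\pm\tau$. So the constant terms, $\lambda E_\tau(p)$ and $E_\tau(p)$ respectively, are $O(\tau^2)$. These functionals are jointly injective on $\cT'$, whence $E_\tau=O(\tau^2)$.

At a moving point, divide the equations $F_\tau=0$ and $\partial_y\lambda F_\tau=0$ by $\tau$. Together with $\partial_x\lambda F_\tau=0$, they give \eqref{lim1} in the limit. For a pair, $\lambda_\pm F_\tau(u\xi,p)$ is divisible by $(u\mp\tau)^2(u\pm\tau)$. Its limit is divisible by $u^3$, which gives \eqref{lim2}.
\end{proof}

\section{Forms of degree at least three}\label{high}
In this section $d\ge3$ and the case is critical, so $2\le c\le n$. We put
\[
m=c+n-1,\qquad t^*=\lfloor cN_1/m\rfloor .
\]
Section \ref{hypersub} gives the inductive step, and Section \ref{highproof} checks its hypotheses.

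\subsection{Restriction to a hyperplane}\label{hypersub}
Given $t_1$ with $c\le t_1\le\min\{t,t^*\}$, put
\[
k_1=\lceil t_1(n-1)/c\rceil,\qquad \epsilon=ck_1-t_1(n-1),\qquad a=t-t_1,\qquad k_2=k-k_1 .
\]
Since $t_1\le t^*$, the integer $N_1-t_1-k_1$ is non-negative. Write it as $f_1+\pi$, with $f_1=\min\{f,N_1-t_1-k_1\}$, and put $t_2=a-\epsilon-2\pi$ and $s_2=t_2+f-f_1$. Then
\begin{equation}\label{ident}
s_2+\epsilon+\pi=N_2-k_2,\qquad ck_2=an+t_1-\epsilon+\chi .
\end{equation}

\begin{proposition}\label{hyper}
Suppose that $(n,d,c,t_1)\ne(3,3,2,5)$, that $t_2\ge0$, and that
\begin{align}
n\lceil a/c\rceil&\le k_2,\label{H1}\\
s_2+n\lfloor t_2/c\rfloor&\ge N_3.\label{H2}
\end{align}
If $\pi>0$, suppose also that $t_1=t^*$, and that $d\ge4$ or $c\ge4$. Then $h=\chi^+$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{limit} with $\Pi=H$. Put $t_1$ marked and $f_1$ unmarked points on $H$, form $\epsilon$ singles and $\pi$ pairs, and leave $s_2$ points off $H$, $t_2$ of them marked. All choices are general. Let $\cT$ be the space of solutions on $H$.

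With the $\pi$ points given by the pairs we have $N_1-k_1$ points on $H$. By induction their solutions have dimension $\epsilon$. The $\epsilon$ general conditions given by the singles then leave $\cT_0=0$.

An element of $\cS$ is $x_0G$, where $G$ has degree $d-1$ and satisfies the following conditions.
\begin{enumerate}[(1)]
\item $G$ is a solution for the $s_2$ points off $H$, and for $\pi$ points of $H$ with two marks each.
\item At $\epsilon$ further points of $H$, $G$ vanishes and $\lambda G|_H$ is singular.
\item $\lambda_iG(p_i)=0$ for the $t_1$ marks on $H$.
\end{enumerate}
We have $\epsilon+\pi\le n$: this is clear if $\pi=0$, and otherwise $t_1=t^*$ gives $c\pi+\epsilon<m$. Any $n$ points lie on a hyperplane, so the points in (1) and (2) are general points of $\PP^n$. Also $s_2\ge2$ by \eqref{H2}.

By \eqref{H1} and Lemma \ref{balanced}(a), conditions (1) and (2) are independent, even with the $\epsilon$ normal derivatives added. So they define a space of dimension $ck_2-an+\epsilon=t_1+\chi$. By \eqref{H2} and Lemma \ref{balanced}(b) in degree $d-2$, this space contains no nonzero multiple of $x_0$. The $t_1$ general conditions (3) therefore leave $\dim\cS=\chi^+$.
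\end{proof}

\subsection{Proof of Theorem C when $d\ge3$}\label{highproof}
We use $N_1=N_0(n+d-1)/d$ repeatedly. It shows that $N_0-N_1/m$ increases with $d$.

\medskip\noindent\emph{Step 1: $t+k-q\le N_1$.}
Since $t+k-q=qm+e+\rho$, we have $q<N_1/m\le4N_0/9$. Also $e\le n-1\le N_0/3$. So Lemma \ref{curve} applies. If the case on $H$ is exception (i), the bound in that lemma is $0$. Hence $h=\chi^+$.

From now on $t+k-q>N_1$. Since $c(t+k-q)=tm+\chi+e$ and $\chi+e<m$, we have $t\ge t^*$.

\medskip\noindent\emph{Step 2: $(n,d)=(2,3),(2,4),(3,3)$.}
For $(2,3)$ the only case is $c=2$, $t=3$, $s=7$. Put the four unmarked points on a line and use \eqref{pencil}. The other cases are listed below. In each of them Proposition \ref{hyper} applies with the stated $t_1$, and $\pi=0$.
\[
\begin{array}{c|cc|ccc|ccc}
(n,d,c)&\multicolumn{2}{c|}{(2,4,2)}&\multicolumn{3}{c|}{(3,3,2)}&\multicolumn{3}{c}{(3,3,3)}\\\hline
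t&5&7&5&7&7&7&8&10\\
k&5&7&8&10&11&7&8&10\\
t_1&3&3&3&4&4&4&5&6
\end{array}
\]
For all other $(n,d)$ we have
\begin{equation}\label{room}
N_0\ge m+N_1/m,\qquad N_1\ge m(m+1)/c .
\end{equation}
Indeed the right sides are convex in $c$. So it suffices to take $c=2$ or $c=n$, and $(n,d)=(2,5)$, $(3,4)$, or $d=3$, $n\ge4$, where the check is direct. The second inequality says that $t^*\ge c+n$. We choose $t_1=\min\{t^*,t-c\}$, so that $t_1\ge n$.

\medskip\noindent\emph{Step 3: $t_1=t-c<t^*$.}
Here $a=c$ and $k_2=n+\lfloor(t_1+\chi)/c\rfloor\ge n$, which is \eqref{H1}. Also $k_2-n<N_1/m+1$, so \eqref{room} gives $k_2\le N_0-c+1$. Thus $N_2-k_2\ge N_3+c-1$. Since
\[
f-(N_1-t_1-k_1)=N_2-k_2-c\ge0,
\]
we have $\pi=0$. Then $t_2=c-\epsilon>0$ and $s_2=N_2-k_2-\epsilon\ge N_3$, so Proposition \ref{hyper} applies.

\medskip\noindent\emph{Step 4: $t_1=t^*\le t-c$.}
Let $r=cN_1-t^*m$, so that $r=c(f_1+\pi)+\epsilon<m$. From \eqref{ident},
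\begin{align*}
c\bigl(k_2-n\lceil a/c\rceil\bigr)&\ge t^*-\epsilon+\chi-n(c-1),\\
c\bigl(s_2+n\lfloor t_2/c\rfloor-N_3\bigr)&\ge cN_0-t^*-\chi-\epsilon m-\pi(c+2n)-n(c-1).
\end{align*}
It is enough that the right sides exceed $-c$. As $-n<\chi<c$, conditions \eqref{H1} and \eqref{H2} follow respectively from
\begin{align*}
B_1&:=t^*-\epsilon-c(n-1)\ge0,\\
B_2&:=cN_0-t^*-\epsilon m-\lfloor r/c\rfloor(c+2n)-n(c-1)\ge0.
\end{align*}
The condition $t_2\ge0$ then holds too. It is clear if $\pi=0$; otherwise $s_2=t_2$, and it follows from \eqref{H2}.

We have $B_1\ge0$ whenever $N_1\ge nm$. This covers $d\ge4$, and $d=3$ with $n\ge8$.

Let $d\ge4$. Since $c+2n\le cm$, we have $\epsilon m+\lfloor r/c\rfloor(c+2n)\le m(m-1)$. So $B_2\ge0$ if
\[
N_0\ge N_1/m+c+3n-3+(n^2-4n+2)/c .
\]
This holds for $n=2$, $d\ge7$ and for $n=3$, $d\ge5$. For $n\ge4$ the right side is convex in $c$, and we may take $d=4$. At $c=2$ the inequality reduces to $3n+1\ge12$, and at $c=n$ it follows from $\frac34\binom{n+2}3\ge5n-6$.

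Let $d=3$, $c\ge4$ and $n\ge8$. Then $t^*\le cN_0/3$, and
\[
\epsilon m+\lfloor r/c\rfloor(c+2n)\le(c-1)m+(n-1)(c+2n)/c .
\]
So $B_2\ge0$ if $n(n+1)/3\ge c+2n-3+2n(n-1)/c^2$. This holds at $c=4$ and $c=n$, hence between them by convexity.

Let $d=3$ and $c=3$. Then $t^*=N_0$ and $r=0$, so $\pi=0$ and $B_1,B_2\ge0$.

Let $d=3$ and $c=2$. Then $t^*=\lfloor n(n+2)/3\rfloor$, $\epsilon=0$ and $B_1\ge0$. If $\pi=0$, then \eqref{H2} follows from $2N_0\ge t^*+n$. We have $r=0$ unless $n\equiv2\pmod3$, and in that case $r=2(n+1)/3$ and $2f+\chi=2N-t(n+2)$ is a non-negative multiple of $n+2$. If this multiple is zero, then $h=0$ by Theorem \ref{known}(b). Otherwise $2f\ge n+1>r$, so $\pi=0$.

\begin{table}[htb]
\[
\begin{array}{c|rrrr||c|rrrr}
(n,d,c)&t^*&r&B_1&B_2&(n,d,c)&t^*&r&B_1&B_2\\\hline
(2,5,2)&4&0&2&4&(6,3,4)&24&8&4&10\\
(2,6,2)&4&2&2&0&(6,3,5)&28&0&3&53\\
(3,4,2)&7&2&3&2&(6,3,6)&30&6&0&48\\
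(3,4,3)&9&0&3&15&(7,3,4)&33&6&7&20\\
(4,3,4)&11&3&-4&-4&(7,3,5)&38&2&6&52\\
(5,3,4)&17&4&1&14&(7,3,6)&42&0&6&91\\
(5,3,5)&19&4&-5&0&(7,3,7)&45&3&0&70
\end{array}
\]
\caption{The remaining triples in Step 4}\label{tableB}
\end{table}

The remaining triples are in Table \ref{tableB}. Only two of them have a negative entry. In both, $c=n$, so $\chi=0$ and $t=k$. For $(5,3,5)$ we have $t\in\{24,26,27,28\}$, $a=t-19$ and $k_2=t-16$, and \eqref{H1} holds. For $(4,3,4)$ we have $t=15$ or $17$. If $t=15$, then $a=4$, $k_2=6$, $t_2=1$ and $s_2=6$, so Proposition \ref{hyper} applies.

\medskip\noindent\emph{Step 5: $(n,d,c,t,s)=(4,3,4,17,18)$.}
Let $P_0,\ldots,P_4$ be the coordinate points, and let $H$ now be a general hyperplane. Put eleven marked points on $H$. Put the other six at $P_0,P_1,P_0+P_1,P_2,P_3,P_4$, and the unmarked point at $\sum P_i$.

By induction the solutions on $H$ have dimension $3$, and evaluation at a general point of $H$ is injective on them. For each of the three marks $\lambda$ on the line $P_0P_1$, the cubic $\lambda F$ vanishes on that line, and so at the point where it meets $H$. Hence $F|_H=0$.

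The residual vector of quadrics has the form $G=\sum_{i<j,\,j\ge2}v_{ij}x_ix_j$ with $v_{ij}\in\C^4$. The six marks impose five independent conditions on each $(v_{0j},v_{1j})$, and two on each of $v_{23},v_{24},v_{34}$. This leaves dimension $15$. The three planes containing $v_{23},v_{24},v_{34}$ span $\C^4$, so the unmarked point leaves dimension $11$. No nonzero such $G$ vanishes on $H$, by Lemma \ref{balanced}(b) in degree one applied to $P_0,\ldots,P_4$. So the eleven marks on $H$ give $G=0$. This completes the proof for $d\ge3$.\qed

\section{Quadrics}\label{quadrics}
In this section $d=2$. Proposition \ref{hyper} has no analogue here, since Lemma \ref{balanced}(a) fails in degree one. Section \ref{smallk} treats small $n$ and small $k$. Section \ref{codimtwo} gives an inductive step from $n-2$ to $n$. Section \ref{nets} treats some cases with $c=3,4$ that this step misses, and Section \ref{quadproof} completes the proof.

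We will refine the degeneration used in Lemma \ref{balanced}. Divide the marked points into classes $S_1,\ldots,S_c$, and divide each class into parts. Give $p\in S_j$ the mark
\begin{equation}\label{perturb}
\omega_j+\tau\alpha\,\omega_u+\tau^2\alpha_p\,\omega_v\qquad(u,v\ne j).
\end{equation}
Here $u$ depends only on the class, and $v$ and $\alpha$ depend only on the part. Different parts have different $\alpha$, and the $\alpha_p$ are distinct. In the limit $\tau\to0$, $F_j$ is singular along $S_j$. By \eqref{line}, the line joining two points of $S_j$ lies on $F_u$ if they are in different parts, and on $F_v$ if they are in the same part.

\subsection{The cases $n\le3$ and $k<2n$}\label{smallk}
\begin{lemma}\label{twon}
Let $k=2n-1$ and $t=c+e$, with $0<e<\min\{c,n\}$. If $n\ge4$, or if $n=3$ and $e=1$, then $h=\chi$.
\end{lemma}
\begin{proof}
Use \eqref{perturb} with $e$ classes of two points and $c-e$ classes of one point. Send all $e$ lines to one component $F_j$ with $|S_j|=1$. By Lemma \ref{scalar}, the components with two singular points vanish, and the others lie in spaces of dimension $n-1$. Projecting from $S_j$ and using Theorem \ref{known}(c), we see that the lines impose $e$ further conditions on $F_j$; for $e=1$ this is clear. So $h\le(c-e)(n-1)-e=\chi$.
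\end{proof}

\begin{proposition}
Theorem C holds for $n=2,3$, and in the critical cases with $q=1$.
\end{proposition}
\begin{proof}
Let $n\le3$. As in Proposition \ref{critical}, we may assume $t>c$ and $k>n$, and that Lemma \ref{balanced} does not apply. For $n=2$ only $c=2$, $t=k=3$ remains, and \eqref{pencil} applies. For $n=3$ we are left with $k\in\{4,5\}$, $c<t<2c$ and $t\le10-k$. Lemma \ref{curve} gives $h(2,3,6)=0$, and Lemma \ref{twon} gives $h(2,3,5)=1$. For $c\ge3$ the bound
\begin{equation}\label{splittwo}
h(c,t,s)\le h(2,3,s)+h(c-2,t-3,s)
\end{equation}
gives the value claimed in Theorem C, in the exceptional cases as well.

Now let $n\ge4$, and let the case be critical with $q=1$. By Lemma \ref{twon} we may assume $\rho\le n-2$. Since $c\rho-en=\chi>-n$ and $c\le n$, we have $e\le\rho$. If $n\ge5$, then $t+k-1\le4n-5\le N_1$ and $1+e<n=N_0$. So Lemma \ref{curve} applies, and no exception occurs on $H$.

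If $n=4$ and $k=6$, Lemma \ref{curve} gives $h(2,3,9)=0$, and \eqref{splittwo} does the rest.

If $n=4$ and $k=5$, then $t=c+1\le5$. Take the ten points $P_i$ and $P_i+P_{i+1}+P_{i+2}$, $i\in\mathbb Z/5$, where the $P_i$ are the coordinate points, and put the marks at $t$ of the $P_i$. Up to a scalar, the only quadric through the ten points that is singular at $P_i$ is
\[
\gamma_i=x_{i+2}x_{i+3}-x_{i+1}x_{i+3}-x_{i+2}x_{i+4}.
\]
These five quadrics are independent. A solution has $\lambda_iF\in\langle\gamma_i\rangle$, and the $c+1$ marks satisfy a linear relation with all coefficients nonzero. So $F=0$.
\end{proof}

\subsection{Restriction to codimension two}\label{codimtwo}
\begin{lemma}\label{ranktwo}
Let $K$ be the function field of an irreducible variety $Y$. Let $\Lambda\subset K^2$ be a complex subspace of dimension at most $2r$ that meets every $K$-line of $K^2$ in dimension at most $r$. Then no nonzero element of $\Lambda$ vanishes at $r$ general points of $Y$.
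\end{lemma}
\begin{proof}
We use induction on $r$. The claim is clear if $\Lambda$ lies in a $K$-line. Otherwise evaluation at a general point has rank two, and its kernel $\Lambda'$ has dimension at most $2r-2$. We must show that no line $l$ has $\dim(\Lambda'\cap l)=r$.

We may assume that some line $l_0$ has $\dim(\Lambda\cap l_0)=r$, and we fix $l_0$ before choosing the point. Evaluation then has rank one on $\Lambda\cap l_0$. If $l$ existed, we would have $l\ne l_0$, and so $\Lambda=(\Lambda'\cap l)\oplus(\Lambda\cap l_0)$. Evaluation would have rank one on $\Lambda$, a contradiction.
\end{proof}

For the rest of this section $n\ge4$, $c\le n+1$ and $t>2c$. Let $x\in\C^2$ and $y\in\C^{n-1}$, so that $\Pi\cong\PP^{n-2}$. The \emph{direction} of a point $(\xi,y)\notin\Pi$ is $[\xi]\in\PP^1$.

Choose $g\ge0$ and $0\le f_2\le f$, with $a:=c-g$ and $a+f_2\le n+1$. Keep $a$ marked and $f_2$ unmarked points off $\Pi$. Put the other $s_1$ points on $\Pi$; of these, $t_1=t-a>c$ are marked. Arrange the points off $\Pi$ in groups of the kinds shown in Table \ref{groups}. The unmarked points are free points, different groups have different directions, and all data are general. A triple is a pair and a single with the same direction.

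\begin{table}[htb]
\[
\begin{array}{l|l|c|l}
\text{group}&\text{points}&\text{weight}&\text{load}\\\hline
\text{free point}&(\xi,y)&0&b+g(b+1)\\
\text{single}&(\tau\xi,p)&1&b+1+g(b+2)\\
\text{chord}&(\xi,y),\ (\xi,y+p)&2&2b+2+g(b+2)\\
\text{pair}&(\pm\tau\xi,p)&c&2b+g(b+2)\\
\text{triple}&(\pm\tau\xi,p),\ (\tau\xi,p')&c+4&3b+4+g(b+3)
\end{array}
\]
\caption{Groups of points off $\Pi$}\label{groups}
\end{table}

Suppose there are $\sigma$ singles, $\delta$ chords, $\pi-\upsilon$ pairs and $\upsilon$ triples. Put
\begin{gather*}
\epsilon=\sigma+2\delta+4\upsilon,\qquad w=c\pi+\epsilon,\qquad b=n+1-a-f_2+\pi,\\
M=c+n-2,\qquad\Delta=2t-c(n+3-c),\qquad D=\Delta-gM+cf_2 .
\end{gather*}
Thus $w$ is the total weight; it counts the conditions that the groups move to $\Pi$. The configuration on $\Pi$ has $\chi$-value $\chi+D$, and
\begin{equation}\label{dimlambda}
cb+gn+\epsilon=2t_1+w-D .
\end{equation}
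We apply Lemma \ref{limit}, taking for $\cT$ the solutions on $\Pi$ that satisfy the following consequences of \eqref{line}:
\begin{itemize}
\item $\lambda E(p)=0$ for both marks $\lambda$ of a chord;
\item $\lambda_\pm E(p'\mp p)=0$ and $\lambda'E(p'\pm p)=0$ for a triple, where $\lambda'$ is the mark at $(\tau\xi,p')$.
\end{itemize}

\begin{lemma}\label{residual}
Suppose that
\begin{enumerate}[\rm(Q1)]
\item at least three of the groups are free points or chords;
\item each group has load at most $t_1$.
\end{enumerate}
Then $\dim\cS\le(w-D)^+$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the space of vectors $F=L+Q$ that satisfy \eqref{lim1}, \eqref{lim2} and the conditions at the fixed points off $\Pi$. We may take the $a$ marks off $\Pi$ to be $\omega_1,\ldots,\omega_a$. Then $\Lambda=\bigoplus\Lambda_j$, with one summand for each component. By (Q1), $F$ is determined by $L$, since a binary quadric with three zeros vanishes.

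Call the fixed points off $\Pi$, and the limits $(0,p)$ of the moving points, the \emph{limit points}. There are $n+1-b$ of them, and they are linearly independent. Let $\ell_\xi$ and $\ell'_\xi$ be a basis of the linear forms in $x$, with $\ell_\xi(\xi)=0$. The condition $L_j(\xi,\cdot)=0$ means that
\begin{equation}\label{shape}
F_j=\ell_\xi\phi+\kappa\,{\ell'_\xi}^2,\qquad\phi\in R_1,\ \kappa\in\C .
\end{equation}
For such $F_j$, each limit point from a group of another direction prescribes the value of $\phi$ there in terms of $\kappa$. A fixed point of direction $\xi$ gives $\kappa=0$.

If $\omega_j$ is a mark of direction $\xi$, then $F_j$ has the form \eqref{shape}, and $\phi$ vanishes at the limit point carrying the mark. Moreover $\kappa=0$ for the marks $\lambda_\pm$, by \eqref{lim2}. So $\dim\Lambda_j$ is $b$ for a free point, $b+1$ for a single, $b+1$ twice for a chord, $b$ twice for a pair, and $b+1,b+1,b+2$ for a triple. For the other $g$ components, the limit points impose independent conditions, so $\dim\Lambda_j=2n+1-(n+1-b)=n+b$. By \eqref{dimlambda}, $\dim\Lambda=2t_1+w-D$.

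Next, the subspace $\Lambda(\xi)$ where $L(\xi,\cdot)=0$ has dimension at most $t_1$, for every $\xi\ne0$. Indeed, a component marked in another direction has $L_j=0$ there, and so vanishes. By \eqref{shape}, each of the $g$ unmarked components contributes at most $b+1$ if the direction $\xi$ has no group or a free point, $b+3$ if it has a triple, and $b+2$ otherwise. The total is bounded by a load, and (Q2) applies.

Regard $\lambda L(\cdot,p)$ as a pair of bilinear functions of $(\lambda,p)\in Y=(\C^c)^*\times\C^{n-1}$. This embeds $\Lambda$ in $K^2$, and $\cS$ is the subspace vanishing at $t_1$ general points of $Y$. A $K$-line meeting $\Lambda$ is spanned by a coprime pair of forms of bidegree $(i,i')$ in $(\lambda,p)$, with $i,i'\le1$. The elements of $\Lambda$ on it are multiples of this pair by forms of bidegree $(1-i,1-i')$.

If $i'=1$, these have dimension at most $c<t_1$. If $(i,i')=(0,0)$, they form a space $\Lambda(\xi)$. If $(i,i')=(1,0)$, they have $L_j=m_j(x)\psi(y)$ with fixed linear forms $m_j$. Projection to a component with $m_j\ne0$ then embeds them in a space $\Lambda(\xi)$. So Lemma \ref{ranktwo}, with $r=t_1$, applies to a subspace of $\Lambda$ of codimension $(w-D)^+$.
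\end{proof}

\begin{lemma}\label{trace}
Suppose that $\epsilon<c$ and $\chi+D-w<c$, and that $c\ge7$ if $\upsilon>0$. Suppose also that no case $(n-2,2,c,t_1,s')$ with $s'\ge s_1$ is exceptional. Then $\dim\cT_0\le(\chi+D-w)^+$.
\end{lemma}
\begin{proof}
Let $\cC$ be the space of solutions on $\Pi$ that vanish also at the $\pi$ points $p$ of the pairs and triples. By induction $\dim\cC=(\chi+D-c\pi)^+<2c$, and evaluation at a general point of $\Pi$ has rank $\min\{c,\dim\cC\}$. Choose a subspace $\cC_1\subset\cC$ of dimension $\min\{\epsilon,\dim\cC\}$ on which this evaluation is injective. It suffices to show that the $\epsilon$ remaining conditions have no nonzero solution in $\cC_1$.

We impose them one group at a time and one mark at a time, starting with $\lambda'$ in each triple. The points at which we evaluate are general, so a general mark that gives one condition lowers a positive dimension by one. It remains to show that $\lambda'$ lowers the dimension by two, when the current space $\cC_2$ has dimension at least two. Note that $\cC_2$ does not depend on $p'$.

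Suppose not. Then the functionals $\lambda'E(p'+p)$ and $\lambda'E(p'-p)$ on $\cC_2$ are proportional for all $\lambda'$. Both evaluation maps have rank at least two, so they are themselves proportional. As $E(p)=0$, all components of all $E\in\cC_2$ are then proportional on a general line through $p$. After division by their greatest common divisor $\gamma$, they become cones with vertex $p$.

Put $n'=n-2$, $N'=N(n',2)$ and $s'=s_1+\pi$. Since $c\ge7$ we have $n'\ge4$, and
\begin{equation}\label{dimC}
0<\dim\cC=c(N'-s')-t_1n'<2c .
\end{equation}

If $\deg\gamma=0$, projection from $p$ gives a nonzero solution on $\PP^{n'-1}$ for $t_1$ marks and $s'-1$ general points. That case has $\chi$-value $\dim\cC-cn'+t_1$. This is negative, because $t_1\le cN'/(c+n')\le cn'/2$. We contradict the inductive hypothesis.

If $\deg\gamma=1$, a reducible quadric contains $s'$ general points, so $s'\le2n'$. But \eqref{dimC} gives $s'(c+n')>c(N'-2)\ge2n'(c+n')$.

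If $\deg\gamma=2$, then $\cC_2=\gamma\otimes U$ with $U\subset\C^c$ and $\dim U\ge2$. At most $c-2$ of the marks on $\Pi$ vanish on $U$. So $\gamma$ is singular at $\beta=t_1-c+2$ of the $s'$ points, and passes through the rest. This forces $\beta\le n'$ and
\[
N'-s'>\beta n'-\tbinom\beta2\ge2n'-1+(\beta-2)(n'-1)/2 .
\]
But \eqref{dimC} gives $N'-s'<n'+2+(\beta-2)n'/c$, which is smaller.
\end{proof}

\begin{corollary}\label{step}
If the hypotheses of Lemmas \ref{residual} and \ref{trace} hold, and
\begin{equation}\label{range}
D+\min\{\chi,0\}\le w\le D,
\end{equation}
then $h=\chi^+$.
\end{corollary}
\begin{proof}
Lemma \ref{limit} gives $h\le(\chi+D-w)^++(w-D)^+=\chi^+$.
\end{proof}

\subsection{Nets and webs}\label{nets}
Consider first exception (ii), with $n\ge5$. Take three free points, with $g=f_2=0$. Then $w=0$, $D=1$ and $b=n-2\le t_1$, so $\cS=0$ by Lemma \ref{residual}. The case on $\Pi$ is again exception (ii). Hence $h\le1$ by induction.

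\begin{lemma}\label{net}
Let $c=3$ and $t=(3n-1)/2$, with $n\ge5$ odd. Then $h=\chi^+$.
\end{lemma}
\begin{proof}
Write $h_n(f)$ for $h$. We have $\chi=(n+9)/2-3f$. Take three free points, with $g=f_2=0$. Then $w=0$ and $D=-1$, and by Lemma \ref{residual} and \eqref{dimlambda} the space $\cS$ is spanned by one vector $F^0=(\ell_{\xi_j}\phi_j)_{j=1}^3$. Here the $\phi_j$ vanish on the plane of the three free points. Thus $h_n(f)\le h_{n-2}(f)+1$.

This suffices if $h_{n-2}(f)=\chi-1$. Otherwise, by induction, either $\chi\le0$ or $(n,f)=(5,2)$. In both cases
\[
h_{n-2}(f)=\chi^+,\qquad h_{n-2}(f-1)-h_{n-2}(f)\le2 .
\]
Put only $f-1$ unmarked points on $\Pi$, and let $p\in\Pi$ be general. Some nonzero $\nu\in(\C^3)^*$ kills $E(p)$ for every solution $E$ on $\Pi$. Choose a mark $(p_1,\lambda_1)$ on $\Pi$ with $\lambda_1$ not proportional to $\nu$. Choose the three free points so that their plane meets $\Pi$ at $p-p_1$. Since $p$ is general, the configuration remains general.

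Now $\phi_j(p)=\phi_j(p_1)$. These three values are not all zero. Otherwise, by symmetry, the $\phi_j$ would vanish at all $t_1\ge n-1$ marked points of $\Pi$, and the part $L^0$ of $F^0$ would be zero. The relation $\sum_j\lambda_{1j}\phi_j(p_1)\ell_{\xi_j}=0$ then shows that all three values are nonzero, and that $\lambda_1$ spans the annihilator of $L^0(\cdot,p)$. So $\nu L^0(\xi,p)\ne0$ for some $\xi$.

Put the last point at $(\tau\xi,p)$. As $\tau\to0$, the limits of solutions satisfy $E(p)=0$ and $\nu L(\xi,p)=0$. The second equation excludes $F^0$. Hence $h_n(f)\le h_{n-2}(f)$.
\end{proof}

\begin{lemma}\label{web}
We have $h^{n,2}(4,2n-1,2n-1)=8-n$ for $5\le n\le8$, and $h^{5,2}(4,9,10)=0$.
\end{lemma}
\begin{proof}
These are the values of $\chi^+$. Use \eqref{perturb} as in the table below. A part is written as its size, with subscript $v$. A class with several parts is enclosed in parentheses, with subscript $u$. The last two columns give the number of lines sent to each $F_j$, and the dimension left for $F_j$ when $s=2n-1$.
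\[
\begin{array}{c|cccc|c|c}
n&S_1&S_2&S_3&S_4&\text{lines}&\text{dimensions}\\\hline
5&(2_3,1)_2&2_4&2_4&2_3&0,2,2,2&0,1,1,1\\
6&3_4&(2_4,1)_3&(2_1,1)_2&2_1&2,2,2,4&0,0,0,2\\
7&(2_4,1,1)_2&3_3&3_4&(2_1,1)_3&1,5,5,4&0,0,0,1\\
8&(2_4,2_4)_2&(2_3,2_4)_1&4_4&3_3&4,4,4,9&0,0,0,0
\end{array}
\]
After projection from $S_j$, the component $F_j$ is a quadric on $\PP^{n-|S_j|}$ through $s-|S_j|$ general points. We must check that each line imposes one condition beyond its two points. This is clear when the points involved can be taken as coordinate points, which covers all but two entries.

For $n=7$, the quadric $F_3$ contains a plane of $\PP^4$ and two lines in a second plane. The quadrics through the first plane cut on the second all the conics through one point, and that point is off the two lines. So the two lines impose five conditions, as required. For $n=8$, the quadric $F_4$ contains a $\PP^3=\{x=0\}\subset\PP^5$ and three general lines. The lines $y=(0,0)$, $y=(x,0)$, $y=(0,x)$ impose the required nine conditions.

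For $n=5$, a tenth general point kills each remaining component.
\end{proof}

\subsection{Proof of Theorem C when $d=2$}\label{quadproof}
There remain the critical cases with $n\ge4$ and $q\ge2$. From $2c+2n+2\le t+k\le N$ we get $n\ge5$ if $c\ge3$, and $n\ge6$ if $c\ge5$. We will choose groups that satisfy the hypotheses of Corollary \ref{step}. A direct calculation gives
\begin{equation}\label{delta}
\Delta(c+n)=c(c-1)(c-2)-2\chi-2cf .
\end{equation}

\noindent\emph{The choice of $g$, $f_2$ and $w$.}
If $\Delta<0$, take $g=0$, $f_2=\lceil-\Delta/c\rceil$ and $w=D$, so that $0\le w<c$. We have $f_2\le f$, since $\Delta<-cf$ would give $\chi\ge c$ by \eqref{delta}. Here $\pi=0$, and \eqref{dimlambda} gives $b\ge2$; in particular $a+f_2\le n+1$.

If $\Delta\ge0$, take $f_2=0$ and put $\Delta'=(\Delta+\min\{\chi,0\})^+$. Let $g\ge0$ be the largest integer for which $w:=\Delta'-gM\ge c(g-1)^+$. Write $w=c\pi+\epsilon$ with $0\le\epsilon<c$. Then $\pi\ge g-1$. By \eqref{delta} and the maximality of $g$,
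\begin{equation}\label{star}
(gM+w)(M+2)\le c(c-1)(c-2),\qquad w<M+cg,\qquad M\ge2c-3 .
\end{equation}
In both cases \eqref{range} holds. It gives $\chi+D-w<c$, and with \eqref{dimlambda},
\begin{equation}\label{tone}
2t_1\ge ab+\epsilon+g(b+n).
\end{equation}

\medskip\noindent\emph{The cases $c\le4$.}
For $c=2$ and $\Delta\ge0$, use \eqref{pencil}. For $c=3$ and $\Delta=-1$, use Lemma \ref{net}. For $c=4$ and $n=5$, the critical cases are $t=9$, $s=9,10$, and Lemma \ref{web} applies. For $c=4$ and $n\ge6$, $\Delta$ is even and is less than $4$ by \eqref{delta}. If $\Delta=2$ and $\chi\ge0$, then $t=s=2n-1$ and $n\le8$, and Lemma \ref{web} applies again.

In all other cases $g=\pi=0$, and we use $w$ singles. If $\Delta\ge0$, then $w\le c-3$. If $\Delta<0$, then $f_2\ge1$, and $w$ is even for $c$ even; for $c=3$ we have excluded $(w,f_2)=(2,1)$. So there are always at least three free points. Since $b\ge2$, \eqref{tone} gives (Q2). An exception on $\Pi$ would require $n=5$, $c\ge3$ and $t=2c+1$, or that we started from exception (ii). These have already been treated.

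\medskip\noindent\emph{The cases $c\ge5$: choice of groups.}
Here $n\ge6$, so no exception occurs on $\Pi$. Take $\upsilon=\min\{\pi,\lfloor\epsilon/4\rfloor\}$, and make up the rest of $\epsilon$ with chords and at most one single. We vary this in one case: for $(c,w)=(7,11)$, where $g=0$, we take a pair, two chords and a free point, which satisfy (Q1).

The number of groups that are free points or chords is $c+f_2-\Phi$, where
\[
\Phi=g+2\pi+\upsilon+\delta+\sigma=g+2\pi-\upsilon+\lceil\epsilon/2\rceil .
\]
We claim that $\Phi\le c-3$. This gives (Q1). It also shows that there are enough marked points. Indeed, if $\upsilon=\pi$, the groups other than free points use $\epsilon-\pi\le c-g$ points. If $\upsilon<\pi$, then $\delta\le1$, and $c-\Phi-\delta>0$ marked points are left free.

The claim is clear if $g=\pi=0$, so we may assume \eqref{star}. If $c=5$, then $M\ge9$, so $g=0$ and $w\le5$, and the claim holds. Let $c\ge6$. By \eqref{star},
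\begin{equation}\label{half}
\frac{gM}c+\pi+\frac\epsilon c\le\frac{(c-1)(c-2)}{2c-1}=\frac c2-\frac54+\frac3{8c-4}<\frac c2-1 .
\end{equation}
If $\upsilon=\pi$, then \eqref{half} and $\epsilon\le c-1$ give
\[
\Phi\le g+\pi+\frac{\epsilon+1}2\le c-\frac94+\frac1c+\frac3{8c-4}<c-2 .
\]
If $\upsilon<\pi$, then $\Phi\le g+3\pi+1$, so we may assume $c\le3\pi+g+3$. Put $j=\pi-g$. By \eqref{star} we have $M>jc$, and when $j\ge1$,
\[
j(gj+\pi)<c-3\le3\pi+g .
\]
Hence $j\le2$, and $j=2$ only if $g=0$. Two possibilities remain.
\begin{itemize}
\item $g\ge1$ and $\pi\le g+1$. As $M\ge3c/2$, \eqref{half} gives $3g+2\pi<c-2\le3\pi+g+1$. This forces $(g,\pi,c)=(1,2,10)$. Then \eqref{star} gives $\epsilon=0$, and $\Phi=5$.
\item $g=0$, $\pi\le2$ and $c\le9$. By \eqref{star}, $w(w+3)\le c(c-1)(c-2)$. So $w\le9,13,16,21$ for $c=6,7,8,9$, and the claim holds unless $(c,w)=(6,9)$. In that case $\Delta$ is even, so $\chi$ is odd and negative, and \eqref{delta} forces $n=6$. But then $6$ divides $\chi=ck-tn$, a contradiction.
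\end{itemize}

\noindent\emph{The cases $c\ge5$: the loads.}
It remains to check (Q2), and that $c\ge7$ when a triple occurs.

Let $g=0$. A triple requires $w\ge c+4$, and so $c\ge7$ by \eqref{star}. If $b\le1$, all loads are at most $c<t_1$. If $b\ge2$, then \eqref{tone} gives (Q2) for free points, singles and pairs, and also for chords, where $\epsilon\ge2$. For a triple we need $(c-6)b+\epsilon\ge8$. This is clear for $c\ge8$. For $c=7$ we have $w\ge12$, so $\epsilon\ge5$; and $w<M$ gives $n\ge8$, so $b=n-5\ge3$.

Let $g\ge1$, so that $c\ge6$ and $b\ge g+\pi$. By \eqref{half}, the number $P=a-\pi$ of limit points satisfies
\[
P>c/2+2-3/c .
\]
Thus $a\ge P\ge5$, and $b+n=2b+P-1\ge2(b+2)$. Also $(a-4)b\ge2$, because $a=5$ implies $b\ge n-4$. With \eqref{tone}, these give (Q2) for all groups but triples. If a triple occurs, then $gM+w\ge3c+1$, so $c\ge9$ by \eqref{star}. Then $P\ge7$, $a\ge8$ and $b\ge2$. Hence $b+n\ge2(b+3)$ and $ab+\epsilon\ge2(3b+4)$, and \eqref{tone} gives (Q2) again.

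So Corollary \ref{step} applies. This completes the proof of Theorem C, and with it of Theorems A and B.\qed

\section{Uniqueness of decompositions; open problems}\label{last}
A.~Massarenti and M.~Mella proved the following \cite{MM}. Let $X\subset\PP^r$ be irreducible and non-degenerate, with non-degenerate Gauss map. If $(s+1)(\dim X+1)\le r+1$ and the $(s+1)$-st secant variety of $X$ is not defective, then a general point of the $s$-th secant variety lies in the span of a unique set of $s$ points of $X$.

\begin{corollary}\label{unique}
Let $d\ge2$, $2\le c\le s$ and $(s+1)(c+n)\le cN$. Suppose that $(n,d,c,s+1)$ is not in the list of Theorem B. Then a general $\cW\in\Sigma_s$ has a unique simultaneous decomposition of length $s$, up to order and scalars. Equivalently, the level algebra $R/\Ann\cW$ is a quotient of the coordinate ring of exactly one set of $s$ points.
\end{corollary}
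\begin{proof}
The variety $\PP^{c-1}\times\PP^n$ embedded by $\mathcal O(1,d)$ is smooth and not linear, so its Gauss map is non-degenerate. Apply Theorem B and the result just quoted to a basis of $\cW$.
\end{proof}

\subsection*{Open problems}
\begin{enumerate}[A.]
\item We have treated forms of one degree. What is the least length of a simultaneous decomposition of general forms of degrees $d_1,\ldots,d_c$?
\item Corollary \ref{unique} leaves open the value $s=\lfloor cN/(c+n)\rfloor$. When is the decomposition unique there?
\item Theorem A concerns the open Hilbert function stratum of $\Grass(c,\cR_d)$. What is the general value of $\mu(\cW)$ when $\dim R_1\circ\cW$ is fixed? For $n=1$ this is the refinement solved in \cite{I}.
\end{enumerate}

\end{document}
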